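\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\e}{\varepsilon}
\newcommand{\w}{\omega}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cU}{\mathcal U}
\newcommand{\cB}{\mathcal B}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\Var}{Var}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prob}{Open Problem}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\setlist[enumerate]{label={\rm(\alph*)},itemsep=1pt}

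\title[Competition, roughness, and the one-third bound]{Competition, roughness, and the one-third bound\\ in first- and last-passage percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Solutions of stochastic Hamilton-Jacobi equations in one space dimension are predicted to fluctuate by $n^{1/3}$ at time $n$, and their characteristics by $n^{2/3}$. We prove that these orders are upper bounds, up to a factor $n^{o(1)}$, for the corner growth model and for first-passage percolation in every dimension, with general i.i.d.\ weights having all moments. The bounds hold for linear data of almost every slope. They also hold for point-to-point passage times in every direction of curvature of the limit shape, and such directions always exist. In these directions the variance is at most $n^{2/3+o(1)}$, where the previous general bound was $n/\log n$. The main step is an inequality for two competing infections, which shows that solutions are essentially never rougher than a random walk. No exact formulas, stationary measures, or unproved hypotheses are used.
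\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The long-time behavior of a stochastic Hamilton-Jacobi (SHJ) equation in one space dimension is believed to be described by the KPZ fixed point and the directed landscape \cite{MQR,DOV}. The geometry of these limits is now known in fine detail. In particular, Rassoul-Agha and Sweeney \cite{RS} have described the region where two eternal solutions with the same velocity disagree, along with its relation to shocks and geodesics. They expect their picture to be typical of inviscid SHJ equations. That expectation rests on a more basic prediction: over a time $n$, solutions should fluctuate by $n^{1/3}$ and characteristics by $n^{2/3}$. For the standard lattice models with general weights, the known bounds do not even exclude fluctuations of order $n^{1/2-o(1)}$. In this paper we prove that the predicted exponents are upper bounds.

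We first review what is known about the exponents, then phrase the problem in terms of Hamilton-Jacobi equations, and then describe our results.

\subsection{The KPZ exponents in percolation}
In first-passage percolation (FPP), the edges of a lattice carry i.i.d.\ weights, and the passage time between two points is the least total weight of a path joining them. The corner growth model (CGM), or planar last-passage percolation, is its directed analogue. At distance $n$, passage times are expected to fluctuate by $n^\chi$ and geodesics to wander by $n^\xi$. In the plane the prediction is $\chi=1/3$ and $\xi=2/3$ \cite{HHF,KPZ}. In higher dimensions both exponents should be smaller. The planar values have been confirmed for the CGM with exponential or geometric weights \cite{Joh,BCS}.

Much less is known for general weights; see \cite{ADH}. Kesten \cite{Kes93} proved that the variance in FPP is $O(n)$. Benjamini, Kalai, and Schramm \cite{BKS} improved this to $O(n/\log n)$ for two-valued weights, and their bound was extended to general weights in \cite{BR,DHS}. Logarithmic improvements for last-passage percolation appear in \cite{Cha14,Gra}. Alexander \cite{Ale} bounded the distance between the mean and its linear approximation by $O(\sqrt n\log n)$. Newman and Piza \cite{NP} proved $\xi\le3/4$ in directions of curvature of the limit shape. The relation $\chi=2\xi-1$ is known for suitably strong definitions of the exponents \cite{Cha13}. For rotationally invariant planar models, a polynomial improvement on Kesten's bound was announced in \cite{BSS}. We know of no published bound below $n^{1-o(1)}$ for the variance in a lattice model with general weights.

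\subsection{Stochastic Hamilton-Jacobi equations}
These percolation models are discrete inviscid SHJ equations, of eikonal type in the case of FPP. The passage time is the action, geodesics are characteristics, and minimizing the passage time plus a terminal cost is the Hopf-Lax-Oleinik formula.

The classical derivation of the exponents has two ingredients. Curvature of the effective Hamiltonian gives $\chi=2\xi-1$. Brownian spatial increments of solutions give $2\chi=\xi$. The second ingredient is the obstacle. It is available when a stationary measure is known explicitly, and this is what drives the proofs in \cite{CG,BCS} and, for a class of non-integrable diffusions, in \cite{LNS}. For general weights there is no such measure to work with. We therefore ask the following.
\begin{enumerate}[label=(\arabic*)]
\item Can solutions be rougher in space than Brownian motion?
\item Are the KPZ exponents upper bounds for general weights?
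\item Do the planar bounds persist in higher dimensions?
\end{enumerate}

\subsection{Our contributions}
Theorem \ref{main:rough} answers the first question in the negative. Theorem \ref{main:fluct} and Corollary \ref{main:FPP} answer the second, giving $\chi\le1/3$ and $\xi\le2/3$ in directions of curvature. For FPP all three results hold in every dimension. We do not prove matching lower bounds, and we do not show that any prescribed direction, such as an axis, is a direction of curvature.

The new tool is Proposition \ref{prop:comp}. Let two infections spread from two sources, and award each edge to the infection that reaches it first. Denying the edge to the loser does not change the earlier of the two arrival times at a distant target. We show that moving one source by a lattice step lowers the mean of this earlier time only through the denied edges. Each such effect is at most the effect of giving one infection a small head start. Summing over edges yields a discrete heat inequality: one spatial step disperses a height difference no more than one toss of a fair coin does.

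Several ideas come from earlier work. Two-type competition goes back to H\"aggstr\"om and Pemantle \cite{HP}. Replacing coordinates along a decision tree is the method of \cite{OSSS}. For the directed landscape, Gu, Quastel, and Xian \cite{GQX} identified the spatial derivative of the height covariance with a coalescence probability, and our inequality is a one-sided counterpart of such identities. Section \ref{sec:fluct} plays fluctuations against wandering by perturbing the slope, as in \cite{CG,BCS} and \cite{NP}.

\subsection{Notation}
Points of $\Z^{d+1}$ are written $(z,s)$ with $z\in\Z^d$, and $s$ is the \emph{level} of the point. The Euclidean and $\ell^1$ norms are $|\cdot|$ and $|\cdot|_1$. We write $a\wedge b=\min(a,b)$, and take integer parts of vectors coordinatewise. The constants $c,C$ may change from line to line.

Events indexed by $n$ hold \emph{with overwhelming probability} (w.o.p.) if their complements have probability $O(n^{-D})$ for every $D$. We write $X\prec Y$ if, for every $\e>0$, $X\le n^\e Y$ w.o.p. Such statements are uniform in the parameters indicated. In particular, they survive union bounds over polynomially many events.

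\section{Setting and main results}

\subsection{The models}
We treat two models together. In both, the weights $\w$ are i.i.d.\ and have finite moments of all orders.

In \emph{FPP}, $d\ge1$ is arbitrary. The weights sit on the nearest-neighbor edges of $\Z^{d+1}$ and are nonnegative. We assume that $\P(\w_e=0)$ is below the critical probability for bond percolation on $\Z^{d+1}$. Paths are self-avoiding, and $T(\gamma)$ is the sum of the weights of the edges of $\gamma$.

In the \emph{CGM}, $d=1$. The weights sit on the vertices of $\Z^2$ and are real and nonconstant. Paths take steps $(0,1)$ and $(1,1)$, and $T(\gamma)$ is the sum of the weights of all vertices of $\gamma$ except the first.

In both models $T(p,q)=\inf T(\gamma)$ over paths from $p$ to $q$, and a minimizer is a \emph{geodesic}. In the CGM, $-T$ is the usual last-passage time for the weights $-\w$, in the coordinates $(z,s-z)$. The \emph{shape function} is $\mu(y)=\lim n^{-1}T(0,\lfloor ny\rfloor)$. In FPP it is a norm on $\R^{d+1}$. In the CGM it is convex and continuous on the cone $\{0\le z\le s\}$, and we set $\mu=\infty$ off this cone.

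Let $\cU=\{\lambda\in\R^d:\lambda\cdot z<\mu(z,0)\text{ for all }z\ne0\}$. This is an open convex set containing $0$, and it equals $\R$ in the CGM. For $\lambda\in\cU$, define the solution with linear data and the \emph{effective Hamiltonian} by
\begin{equation}\label{hdef}
h_n^\lambda(p)=\min_{z\in\Z^d}\bigl\{T(p,p+(z,n))-\lambda\cdot z\bigr\},
\qquad
H(\lambda)=\sup_{\theta\in\R^d}\{\lambda\cdot\theta-\mu(\theta,1)\}.
\end{equation}
A path attaining the minimum is called \emph{optimal}. The field $h_n^\lambda$ is stationary, and $H$ is finite and convex on $\cU$. Throughout, $\cK$ denotes a compact subset of $\cU$.

\subsection{Roughness}
Our first theorem bounds spatial increments at every slope.

\begin{thm}\label{main:rough}
The following hold uniformly in $\lambda\in\cK$.
\begin{enumerate}
\item In both models, uniformly in $x\in\Z^d$ with $|x|\le n^2$,
\[|h_n^\lambda(x,0)-h_n^\lambda(0)|\prec|x|^{1/2}.\]
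\item In FPP with weights in an interval $[a,b]\subset(0,\infty)$, there is a constant $C$ such that for all $n\ge1$, $x\in\Z^d$, and $t\in\R$,
\[\E\exp\bigl\{t\bigl(h_n^\lambda(x,0)-h_n^\lambda(0)\bigr)\bigr\}\le e^{Ct^2|x|}.\]
\end{enumerate}
\end{thm}

The bound in part (b) passes to weak limits as $n\to\infty$. It therefore holds for the Busemann functions, or eternal solutions, obtained in this way. Their counterparts in the directed landscape have Brownian increments.

\subsection{Fluctuations and geodesics}

\begin{defn}
A slope $\lambda\in\cU$ is \emph{regular} if there are $\theta\in\R^d$ and $C$ such that
\[H(\lambda+\delta)\le H(\lambda)+\theta\cdot\delta+C|\delta|^2\quad\text{for all small }\delta.\]
\end{defn}

In this case $\theta=\nabla H(\lambda)$ and $H(\lambda)=\lambda\cdot\theta-\mu(\theta,1)$. By Alexandrov's theorem, \emph{Lebesgue-almost every slope is regular}.

\begin{thm}\label{main:fluct}
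In either model, let $\lambda$ be regular, $\theta=\nabla H(\lambda)$, and $q_n=(\lfloor n\theta\rfloor,n)$.
\begin{enumerate}
\item $|h_n^\lambda(0)+nH(\lambda)|\prec n^{1/3}$.
\item $|T(0,q_n)-n\mu(\theta,1)|\prec n^{1/3}$.
\item For every $\e>0$, the variances of $h_n^\lambda(0)$ and $T(0,q_n)$ are $O(n^{2/3+\e})$.
\item All optimal paths for $h_n^\lambda(0)$, and all geodesics from $0$ to $q_n$, stay within distance $\prec n^{2/3}$ of the line spanned by $(\theta,1)$.
\end{enumerate}
\end{thm}

The exponents cannot be lowered in general, since they are attained in the CGM with exponential last-passage weights \cite{BCS}.

For FPP the result can be stated without a distinguished coordinate. Let $\cB=\{\mu\le1\}$ be the limit shape and $\mu^*(\nu)=\max_{y\in\cB}\nu\cdot y$ its support function. Call $\zeta\in\partial\cB$ a \emph{direction of curvature} if there are $\nu$ and $C$ with $\nu\cdot\zeta=1$ and
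\begin{equation}\label{curv}
\mu^*(\nu')\le\nu'\cdot\zeta+C|\nu'-\nu|^2\quad\text{for all }\nu'\text{ near }\nu.
\end{equation}
This holds if $\cB$ lies in a Euclidean ball whose boundary contains $\zeta$, which is the condition of \cite{NP}. A point of $\cB$ farthest from the origin is an example. By Alexandrov's theorem, \eqref{curv} also holds at the contact point of the supporting hyperplane with almost any normal.

\begin{cor}\label{main:FPP}
Consider FPP in any dimension, and let $\zeta$ be a direction of curvature. Then
\[|T(0,\lfloor n\zeta\rfloor)-n|\prec n^{1/3}\qquad\text{and}\qquad\Var T(0,\lfloor n\zeta\rfloor)\le n^{2/3+o(1)}.\]
All geodesics from $0$ to $\lfloor n\zeta\rfloor$ stay within distance $\prec n^{2/3}$ of the line spanned by $\zeta$.
\end{cor}

\begin{rmk}
If $\mu$ is differentiable, then distinct regular slopes give distinct directions, so uncountably many directions are covered. For recent work on differentiability, which we do not use, see \cite{JRS,OAI}.
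\end{rmk}

Three questions remain open.

\begin{prob}
For continuous weights, does Corollary \ref{main:FPP} hold in every direction? Can the factor $n^{o(1)}$ be removed?
\end{prob}

\begin{prob}
For $d\ge2$, can the exponent $1/2$ in Theorem \ref{main:rough} be lowered?
\end{prob}

\begin{prob}
For $d=1$ and continuous weights, do the rescaled passage times converge to the directed landscape? Does the instability graph of \cite{RS} then describe the eternal solutions at large scales?
\end{prob}

\section{Properties of passage times}\label{sec:inputs}

This section lists the results about the two models that we take from the literature, and draws some first consequences.

\begin{enumerate}
\item (Shape theorem) \cite{CD,Mar} Almost surely, $T(0,p)-\mu(p)=o(|p|)$ as $|p|\to\infty$ through points with $\mu(p)<\infty$.
\item (Path lengths) \cite[Proposition 5.8]{Kes86} In FPP there are $c,C>0$ such that for every $k$,
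\begin{equation}\label{Kesten}
\P\{\text{some path from $0$ with at least $k$ steps has }T(\gamma)<ck\}\le Ce^{-ck}.
\end{equation}
\item (Lower tail) \cite{Ahl} In FPP, for every $\e>0$ there are $c,C>0$ such that for every $p$,
\begin{equation}\label{LD}
\P\{T(0,p)<(1-\e)\mu(p)\}\le Ce^{-c|p|}.
\end{equation}
\item (Boundary behavior) \cite{Mar} In the CGM, as $\theta\searrow0$,
\begin{equation}\label{Martin}
\mu(\theta,1)=\mu(1-\theta,1)=\E\w_0-(2+o(1))\sqrt{\theta\Var\w_0}.
\end{equation}
\end{enumerate}

By \eqref{Martin}, every subgradient of $H$ in the CGM lies in $(0,1)$.

For $q-p=(z,s)$, define the \emph{excess}
\[\cE_\lambda(p,q)=T(p,q)-\lambda\cdot z+sH(\lambda).\]
For a path $\gamma$ from $p$ to $q$, define $\cE_\lambda(\gamma)$ in the same way with $T(\gamma)$ in place of $T(p,q)$. The excess is subadditive, and
\begin{equation}\label{tilt}
\cE_{\lambda+\delta}(p,q)=\cE_\lambda(p,q)-\delta\cdot z+s\bigl(H(\lambda+\delta)-H(\lambda)\bigr).
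\end{equation}
Let $Y_n^\lambda(p)=h_n^\lambda(p)+nH(\lambda)$. This is the least excess from $p$ to a point $n$ levels higher. Abbreviate $Y_n^\lambda=Y_n^\lambda(0)$.

\begin{lem}\label{lm:apriori}
Fix $\e>0$. W.o.p.\ as $N\to\infty$, the following hold for all $\lambda\in\cK$, $p\in[-N,N]^{d+1}$, and $1\le n\le N$.
\begin{enumerate}
\item All weights in $[-3N,3N]^{d+1}$ are at most $N^\e$ in absolute value.
\item In FPP, a path from $p$ with passage time $t$ has at most $C(t+N^\e)$ steps. Moreover, $T(p,p+(z,s))-\lambda\cdot z\ge c|(z,s)|-N^\e$ for all $(z,s)$.
\item $|h_n^\lambda(p)|\le CnN^\e$. Optimal paths exist and have at most $CnN^\e$ steps.
\item $\cE_\lambda(p,q)\ge-N^\e$ whenever the level of $q$ is at most that of $p$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (a) is Markov's inequality. In the CGM it implies (c), and (d) is trivial. Consider FPP.

The first claim in (b) follows from \eqref{Kesten}. Reflection symmetry and convexity give $\mu(z,s)\ge\mu(z,0)$. By compactness, there is then $c_0>0$ with $\lambda\cdot z\le(1-2c_0)\mu(z,s)$ for all $\lambda\in\cK$ and all $(z,s)$. By \eqref{LD}, w.o.p.\ $T(p,q)\ge(1-c_0)\mu(q-p)$ whenever $|q-p|\ge N^{\e/2}$. Using $T\ge0$ for closer pairs gives the second claim in (b). The same inequality for $\lambda\cdot z$ shows that $H<0$ on $\cK$, so (d) follows from (b).

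Finally, the vertical path gives $h_n^\lambda(p)\le nN^\e$. By (b), a path that does at least as well has displacement, passage time, and length at most $CnN^\e$, and $h_n^\lambda(p)\ge-N^\e$. This proves (c).
\end{proof}

Part (c), applied with all $N\ge n$, shows that each moment of $h_n^\lambda(0)$ grows at most polynomially. The shape theorem and part (b) show that $Y_n^\lambda/n\to0$ in probability. The next lemma is the usual doubling argument for locating the median.

\begin{lem}\label{lm:center}
Let $a_n$ be a median of $Y_n^\lambda$. Suppose $|Y_n^\lambda-a_n|\prec\sigma_n$, where $\sigma_n\ge1$ and $\sigma_{2n}\le2^{3/4}\sigma_n$. Then $|Y_n^\lambda|\prec\sigma_n$. If the hypothesis is uniform over a family of slopes in $\cK$ and sequences $\sigma_n$, then so is the conclusion.
\end{lem}

\begin{proof}
Let $q$ be the endpoint of an optimal path for $h_n^\lambda(0)$. Let $q'$ be a point at level $n$ on an optimal path for $h_{2n}^\lambda(0)$. Then
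\[Y_n^\lambda+Y_n^\lambda(q')\le Y_{2n}^\lambda\le Y_n^\lambda+Y_n^\lambda(q).\]
W.o.p.\ $|q|,|q'|\le n^2$. A union bound therefore gives $|a_{2n}-2a_n|\le Cn^\e\sigma_n$ for all large $n$. Since $a_n/n\to0$, for $\e<1/4$ we get
\[|a_n|\le\sum_{j\ge0}2^{-j-1}|a_{2^{j+1}n}-2a_{2^jn}|\le Cn^\e\sigma_n.\qedhere\]
\end{proof}

In the CGM, a path can be moved sideways only at a step of the appropriate type. The following lemma supplies such steps. It is proved in Appendix \ref{app}.

\begin{lem}\label{lm:runs}
In the CGM, fix $\e>0$. W.o.p., uniformly in $\lambda\in\cK$, no optimal path for $h_n^\lambda(0)$ has $n^\e$ consecutive equal steps.
\end{lem}

\section{The competition inequality}\label{sec:comp}

The argument in this section is independent of the model. Let $\w=(\w_e)$ be i.i.d.\ variables with values in $[a,b]$, indexed by a countable set. Let $\tau$ act on configurations by permuting the indices. Let $A_1$ and $A_2$ be nondecreasing measurable functions of the coordinates in a finite set $F$. Write $M=|F|$, and suppose each $A_i$ has oscillation at most $R$.

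A \emph{competition} is a rule that lists $F$ as $e_1,\dots,e_M$ and awards $e_k$ to a player $i_k\in\{1,2\}$. The pair $(e_k,i_k)$ must be a measurable function of $\w_{e_1},\dots,\w_{e_{k-1}}$. We say that $e_1,\dots,e_k$ are \emph{revealed} at stage $k$.

For a configuration $\w'$, let $A_i^k(\w')$ be the value of $A_i$ at the configuration whose $e$th coordinate is
\[
\begin{cases}
\w_e&\text{if $e$ is revealed at stage $k$ and was awarded to player $i$},\\
b&\text{if $e$ is revealed at stage $k$ and was awarded to the other player},\\
\w'_e&\text{if $e$ is not revealed at stage $k$}.
\end{cases}
\]
Thus $A_i^0=A_i$, while $A_i^M$ does not depend on $\w'$.

From now on $\w'$ is an independent copy of $\w$. Let $\w^k$ equal $\w$ on $\{e_1,\dots,e_k\}$ and $\w'$ elsewhere. Then $\w^k$ has the law of $\w$, and the competition run on $\w^k$ makes the same first $k+1$ choices as it does on $\w$.

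\begin{defn}\label{def:fair}
The competition is \emph{fair} if $A_1^M\wedge A_2^M=(A_1\wedge A_2)(\w)$ for every $\w$. It is \emph{$(K,\beta)$-stable} if, for each $k<M$, the following holds for $i=1,2$ outside an event of probability $\beta$:
\begin{equation}\label{stable}
A_i^k(\w')=(A_1\wedge A_2)(\w^k)\quad\Longrightarrow\quad A_i^k(\tau^{\pm1}\w')\le A_i^k(\w')+K.
\end{equation}
\end{defn}

In words, stability says that shifting the unrevealed weights costs the winner at most $K$. Note that $A_i^k(\w)$ is nondecreasing in $k$. In a fair competition we therefore have
\begin{equation}\label{fairk}
A_1^k(\w)\wedge A_2^k(\w)=(A_1\wedge A_2)(\w)\quad\text{for all }k\text{ and }\w.
\end{equation}

\begin{prop}\label{prop:comp}
If there is a fair, $(K,\beta)$-stable competition, then
\[\E\bigl[A_1(\w)\wedge A_2(\tau\w)\bigr]\ge\tfrac12\E\bigl[A_1\wedge(A_2+2K)\bigr]+\tfrac12\E\bigl[A_1\wedge(A_2-2K)\bigr]-MR\beta.\]
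\end{prop}

\begin{proof}
Define
\[U_k(t)=\E\bigl[A_1^k(\w')\wedge(A_2^k(\w')+t)\bigr]\quad\text{and}\quad V_k=\E\bigl[A_1^k(\w')\wedge A_2^k(\tau\w')\bigr].\]
We claim that for $k<M$,
\begin{equation}\label{onestep}
V_{k+1}-V_k\le\bigl(U_{k+1}(K)-U_k(K)\bigr)+\bigl(U_{k+1}(-K)-U_k(-K)\bigr)+R\beta.
\end{equation}
Write $\E_k$ for the conditional expectation given $\w_{e_1},\dots,\w_{e_k}$. We estimate the conditional contribution to each term in \eqref{onestep}.

Suppose first that $i_{k+1}=1$. Put $e=e_{k+1}$, $X=A_1^k$, $Z=A_2^k$, and $\wh Z=A_2^{k+1}$. Under the conditioning, $X$, $Z$, and $\wh Z$ are deterministic functions of a configuration. They satisfy $0\le\wh Z-Z\le R$, and $\wh Z$ does not depend on the $e$th coordinate. Also, $A_1^{k+1}(\w')$ is obtained from $X(\w')$ by replacing $\w'_e$ with the independent copy $\w_e$. Hence the contribution to $U_{k+1}(t)-U_k(t)$ is
\begin{equation}\label{Uinc}
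\E_k\bigl[X(\w')\wedge(\wh Z(\w')+t)-X(\w')\wedge(Z(\w')+t)\bigr]\ge0.
\end{equation}

Now consider $V$. If $f$ and $g$ are bounded and nondecreasing, then the events $\{f(\w'_e)>y\}$ and $\{g(\w'_e)>y\}$ are nested, and so positively correlated. Integrating over $y$ gives $\E[f(\w_e)\wedge g(\w'_e)]\le\E[f(\w'_e)\wedge g(\w'_e)]$. Apply this with all other coordinates of $\w'$ held fixed to get
\[\E_k\bigl[A_1^{k+1}(\w')\wedge\wh Z(\tau\w')\bigr]\le\E_k\bigl[X(\w')\wedge\wh Z(\tau\w')\bigr].\]
Since $\tau^{-1}\w'$ has the law of $\w'$, the contribution to $V_{k+1}-V_k$ is at most
\[\E_k\bigl[\Gamma\bigl(X(\tau^{-1}\w')\bigr)\bigr],\qquad\text{where }\ \Gamma(y)=y\wedge\wh Z(\w')-y\wedge Z(\w').\]
The function $\Gamma$ is nondecreasing, takes values in $[0,R]$, and is constant on $[\wh Z(\w'),\infty)$.

We check that whenever \eqref{stable} holds,
\begin{equation}\label{Gamma}
\Gamma\bigl(X(\tau^{-1}\w')\bigr)\le\Gamma\bigl(X(\w')+K\bigr).
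\end{equation}
If $X(\w')\ge\wh Z(\w')$, then the right-hand side is the maximum of $\Gamma$. Otherwise, apply \eqref{fairk} to the configuration $\w^k$ at stage $k+1$. It gives
\[X(\w')=X(\w')\wedge\wh Z(\w')=(A_1\wedge A_2)(\w^k).\]
Then \eqref{stable} yields $X(\tau^{-1}\w')\le X(\w')+K$, and \eqref{Gamma} follows.

The conditional mean of the right-hand side of \eqref{Gamma} is \eqref{Uinc} with $t=-K$. The term with $t=K$ is nonnegative. This proves the conditional form of \eqref{onestep} when $i_{k+1}=1$, with $\beta$ replaced by the conditional probability that \eqref{stable} fails. When $i_{k+1}=2$, the same argument applies with the players exchanged, $\tau$ replaced by $\tau^{-1}$, and $t=K$ in place of $t=-K$. Taking expectations proves \eqref{onestep}.

By fairness, $V_M=U_M(0)=U_0(0)$. By concavity, $U_M(K)+U_M(-K)\le2U_M(0)$. Summing \eqref{onestep} over $k$ thus gives
\[V_0\ge U_0(K)+U_0(-K)-U_0(0)-MR\beta.\]
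Finally, $U_0(\pm K)\ge\frac12U_0(0)+\frac12U_0(\pm2K)$ by concavity.
\end{proof}

\section{Increments of solutions}\label{sec:incr}

We now apply Proposition \ref{prop:comp} to solutions started from two points. Fix $\lambda\in\cK$ and $\e\in(0,1/10)$. Put $N=n^4$, $b=N^\e$, and $\Lambda=[-N,N]^{d+1}$. In this section $\w$ denotes the weights truncated to $[-b,b]$. Let $\wt h(x)$ be defined like $h_n^\lambda(x,0)$, but with the truncated weights and with paths confined to $\Lambda$. Then $|\wt h(x)|\le CN^2$. By Lemma \ref{lm:apriori}, w.o.p.\ $\wt h(x)=h_n^\lambda(x,0)$, with the same optimal paths, for all $|x|\le2n^2$.

Fix such an $x$, a real number $m$, and a unit vector $u\in\Z^d$. Let $\tau$ be the translation $(\tau\w)_e=\w_{e+(u,0)}$, and set
\[A_1=\wt h(0),\qquad A_2=\wt h(x)+m.\]
Put $p_1=0$, $p_2=(x,0)$, $m_1=0$, and $m_2=m+\lambda\cdot x$. Then $A_i$ is the minimum of $m_i+T(\gamma)-\lambda\cdot z$ over paths $\gamma$ in $\Lambda$ from $p_i$ to a point $(z,n)$. For a vertex $v$, let $f(v)$ be the minimum of $m_i+T(\gamma)$ over $i\in\{1,2\}$ and paths in $\Lambda$ from $p_i$ to $v$.

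Call a configuration \emph{good} if it has both of the following properties:
\begin{enumerate}[label=(\roman*)]
\item The minimizing paths for $A_1$ and $A_2$ avoid the boundary of $\Lambda$.
\item In FPP, every path in $\Lambda$ with passage time at most $2b$ has at most $Cb$ steps. In the CGM, the minimizing paths have no $b$ consecutive equal steps.
\end{enumerate}
Goodness does not depend on $m$. By Lemmas \ref{lm:apriori} and \ref{lm:runs}, the probability $\beta$ that $\w$ is not good is $O(N^{-D})$ for every $D$.

\begin{lem}\label{lm:exists}
In both models there is a fair, $(Cb^2,\beta)$-stable competition.
\end{lem}

\begin{proof}
We start with an observation common to both models. Suppose that $\w^k$ is good and that $A_i^k(\w')=(A_1\wedge A_2)(\w^k)$. Let $\gamma$ attain $A_i^k(\w')$. The weights used in $A_i^k(\w')$ dominate those of $\w^k$, so the two must agree along $\gamma$. Hence $\gamma$ is minimizing for $A_i(\w^k)$. Moreover, each initial segment of $\gamma$ attains $f$, where $f$ is computed in $\w^k$.

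Let $\w''$ be $\tau\w'$ or $\tau^{-1}\w'$. For the corresponding sign, $\w''$ gives to $e\mp(u,0)$ the weight $\w'_e$. To prove \eqref{stable}, we modify $\gamma$ so that its tail is translated by $\mp(u,0)$.

\smallskip\emph{FPP.} Run Dijkstra's algorithm in $\Lambda$ from the sources $p_i$, with initial times $m_i$ and a fixed rule for ties. It settles the vertices in nondecreasing order of $f$. Each vertex is settled either as the source $p_i$, and is then colored $i$, or from a settled neighbor, whose color it inherits. When a vertex is settled, reveal its unrevealed edges one at a time and award them to its color. These choices depend only on weights already revealed.

The path in the resulting forest that leads to a vertex $v$ attains $f(v)$. All its edges were awarded to the color of $v$. Hence the competition is fair.

Let $t$ be the value of $f$ at the vertex from which $e_{k+1}$ is revealed. At stage $k$, each revealed edge has an endpoint with $f\le t$, and each unrevealed edge has $f\ge t$ at both endpoints. Cut $\gamma$ at its first vertex with $f\ge t$ and at its first vertex with $f>t+b$. This gives three pieces, some of which may be empty.

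The first piece consists of revealed edges, so its cost is the same for $\w'$ and $\w''$. The second has passage time at most $2b$, and hence at most $Cb$ edges. Every vertex of the third piece has $f>t+b$, so its neighbors have $f>t$. The third piece and its translate therefore both consist of unrevealed edges, and the translate lies in $\Lambda$. Thus the translate costs under $\w''$ exactly what the third piece costs under $\w'$.

Follow the first two pieces, take one step $\mp(u,0)$, follow the translate, and erase any loops. If the third piece is absent, keep $\gamma$. The resulting path ends on level $n$ and shows that
\begin{equation}\label{cost}
A_i^k(\w'')\le A_i^k(\w')+(Cb+1)b+|\lambda|.
\end{equation}

\smallskip\emph{CGM.} Color the source $p_i$ with $i$. If the sources coincide, use the color with the smaller $m_i$. Reveal the vertices of levels $1,\dots,n$ one level at a time. Before revealing a vertex, award it to the color of a predecessor with the least value of $f$. Vertices that cannot be reached from either source are awarded arbitrarily. As before, $f(v)$ is attained by a path of one color, so the competition is fair.

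Suppose $e_{k+1}$ lies on level $s$. Then lower levels are revealed and higher levels are not. Follow $\gamma$ up to level $s$, and then on to its next step of the type whose replacement by the other type moves the path by $\mp(u,0)$. Make this replacement and follow the translate of $\gamma$ from there on. If there is no such step, keep $\gamma$.

By goodness, only the weights collected on at most $b+2$ levels have changed, each by at most $2b$. Hence $A_i^k(\w'')\le A_i^k(\w')+2b(b+2)+|\lambda|$.

\smallskip In both models, $\w^k$ fails to be good with probability $\beta$. This proves stability.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main:rough}]
Part (a). Let $K=Cb^2$ and $\psi(x,m)=\E\bigl(\wt h(0)-\wt h(x)-m\bigr)^+$. Then
\[\E[A_1\wedge(A_2+t)]=\E\wt h(0)-\psi(x,m+t).\]
W.o.p.\ $A_2(\tau\w)=\wt h(x+u)+m$, and the difference of the two sides is always $O(N^2)$. Proposition \ref{prop:comp} and Lemma \ref{lm:exists} give, for every $D$ and uniformly in $m$,
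\begin{equation}\label{heat}
\psi(x+u,m)\le\tfrac12\psi(x,m+2K)+\tfrac12\psi(x,m-2K)+O(N^{-D}).
\end{equation}
Since $\psi(0,m)=(-m)^+$, iterating along a shortest lattice path from $0$ to $x$ yields
\begin{equation}\label{walk}
\psi(x,m)\le\E\bigl(2KS_{|x|_1}-m\bigr)^++O(N^{-D}),
\end{equation}
where $S$ is a simple symmetric random walk.

Take $m=N^\e K|x|^{1/2}$. By Hoeffding's inequality, the right-hand side of \eqref{walk} is $O(N^{-D})$. It bounds $\P\{\wt h(0)-\wt h(x)>m+1\}$. The opposite tail follows from stationarity, on replacing $x$ by $-x$. Since $\e$ is arbitrary, part (a) follows.

Part (b). Now let $b$ be the upper bound on the weights, fix $n$ and $x$, and let $N\to\infty$. A path with passage time at most $2b$ has at most $2b/a$ steps. So \eqref{cost}, and hence \eqref{walk}, hold with a constant $K$. By Fatou's lemma,
\[\E\bigl(h_n^\lambda(0)-h_n^\lambda(x,0)-m\bigr)^+\le\E\bigl(2KS_{|x|_1}-m\bigr)^+\quad\text{for all }m.\]
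For $t>0$, integrate this against $t^2e^{tm}\,dm$. The result bounds $\E e^{t(h_n^\lambda(0)-h_n^\lambda(x,0))}$ by $(\cosh2Kt)^{|x|_1}\le e^{2K^2t^2|x|_1}$. Stationarity gives the other sign.
\end{proof}

\section{Fluctuations and localization}\label{sec:fluct}

Lemma \ref{lm:tube} bounds fluctuations in terms of wandering, and Lemma \ref{lm:local} goes in the opposite direction. Proposition \ref{prop:fluct} iterates the two.

\begin{lem}\label{lm:tube}
Let $W\ge1$ and $\theta\in\R^d$. Suppose that the maximum of $|z-s\theta|$, over points $(z,s)$ on optimal paths for $h_n^\lambda(0)$, is $\prec W$. If $a_n$ is a median of $Y_n^\lambda$, then $|Y_n^\lambda-a_n|\prec\sqrt W$. This is uniform in $\lambda\in\cK$, $\theta$, and $W$.
\end{lem}

\begin{proof}
By Lemma \ref{lm:apriori}(c), the hypothesis always holds with $(\theta,W)=(0,n)$. So we may assume $W\le n$.

Fix a small $\e>0$. W.o.p.\ $h_n^\lambda(0)$ is unchanged when paths are confined to the tube $\{|z-s\theta|\le n^\e W\}$. Choose $x\in\Z^d$ with $|x|=\lceil3n^\e W\rceil$. The tube and its translate by $(x,0)$ are disjoint, so the two confined values are independent.

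Let $Y'$ be an independent copy of $Y_n^\lambda$. Theorem \ref{main:rough}(a) now shows that $|Y_n^\lambda-Y'|\le n^\e\sqrt W$ w.o.p. The lemma follows from the inequality $\P\{|Y_n^\lambda-a_n|>t\}\le2\P\{|Y_n^\lambda-Y'|>t\}$.
\end{proof}

Taking $W=n$ and applying Lemma \ref{lm:center} gives
\begin{equation}\label{base}
|Y_n^\lambda|\prec n^{1/2}\quad\text{uniformly in }\lambda\in\cK.
\end{equation}

\begin{defn}
A triple $(\lambda,\eta,\kappa)$ is \emph{admissible} if $0<\eta\le1$, the closed ball of radius $\eta$ about $\lambda$ lies in $\cK$, and $H$ is within $\kappa$ of an affine function on this ball. For such a triple, put
\[\sigma_n=\eta^{-1}+(n\kappa/\eta)^{1/2}.\]
\end{defn}

Let $(\lambda,\eta,\kappa)$ be admissible and let $\theta$ be a subgradient of $H$ at $\lambda$. Then for $|\delta|\le\eta$,
\begin{equation}\label{second}
0\le H(\lambda+\delta)-H(\lambda)-\theta\cdot\delta\le H(\lambda+\delta)+H(\lambda-\delta)-2H(\lambda)\le4\kappa.
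\end{equation}
Also, $(\lambda+\delta,\eta/2,\kappa)$ is admissible when $|\delta|\le\eta/2$.

\begin{lem}\label{lm:local}
Let $\alpha\in[0,1/2]$. Suppose $|Y_n^\lambda|\prec n^\alpha\sigma_n$ uniformly over admissible triples. Then the following hold with the same uniformity.
\begin{enumerate}
\item If $p$ and $q$ are random points with $|p|,|q|\prec n$, then $-\cE_\lambda(p,q)\prec n^\alpha\sigma_n$.
\item Let $\gamma$ be a random path from $0$ with $\prec n$ steps and $\cE_\lambda(\gamma)\prec n^\alpha\sigma_n$. Let $\theta$ be a subgradient of $H$ at $\lambda$. Then
\[\max_{(z,s)\in\gamma}|z-s\theta|\prec\frac{n^\alpha\sigma_n+n\kappa}{\eta}.\]
\end{enumerate}
\end{lem}

\begin{proof}
Part (a). Fix a small $\e>0$. By a union bound, it suffices to treat deterministic $p$ and $q$ with $|p|,|q|\le n^{1+\e}$. Let $s$ be the level of $q-p$. If $s\ge n^\e$, then w.o.p.
\[\cE_\lambda(p,q)\ge Y_s^\lambda(p)\ge-s^{\alpha+\e}\sigma_s\ge-Cn^{\alpha+3\e}\sigma_n.\]
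If $s<n^\e$, then parts (c) and (d) of Lemma \ref{lm:apriori}, with $N=n^2$, give $\cE_\lambda(p,q)\ge-Cn^{3\e}$.

Part (b). Let $q$ be the endpoint of $\gamma$, and let $p=(z,s)\in\gamma$ attain the maximum. By part (a),
\[\cE_\lambda(0,p)\le\cE_\lambda(\gamma)-\cE_\lambda(p,q)\prec n^\alpha\sigma_n.\]
Let $\delta$ be one of the $2d$ vectors of length $\eta/2$ along the coordinate axes. By \eqref{tilt}, \eqref{second}, and part (a) at the slope $\lambda+\delta$,
\[\delta\cdot(z-s\theta)\le\cE_\lambda(0,p)-\cE_{\lambda+\delta}(0,p)+4|s|\kappa\prec n^\alpha\sigma_n+n\kappa.\qedhere\]
\end{proof}

\begin{prop}\label{prop:fluct}
Uniformly over admissible triples, $|Y_n^\lambda|\prec\eta^{-1}+(n\kappa/\eta)^{1/2}$.
\end{prop}

\begin{proof}
By \eqref{base}, the hypothesis of Lemma \ref{lm:local} holds with $\alpha=1/2$. Suppose it holds with some $\alpha\le1/2$. An optimal path has excess $Y_n^\lambda$, so Lemma \ref{lm:local}(b) applies to it. We may therefore use Lemma \ref{lm:tube} with $W=(n^\alpha\sigma_n+n\kappa)/\eta$. Since $\eta^{-1}\le\sigma_n$,
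\[|Y_n^\lambda-a_n|\prec\sqrt W\le n^{\alpha/2}(\sigma_n/\eta)^{1/2}+(n\kappa/\eta)^{1/2}\le2n^{\alpha/2}\sigma_n.\]
For a fixed triple, $n^{\alpha/2}\sigma_n$ grows by a factor of at most $2^{3/4}$ when $n$ is doubled. By Lemma \ref{lm:center}, the hypothesis holds with $\alpha/2$. It therefore holds with every $\alpha>0$, which is the claim.
\end{proof}

\section{Steering a path to a point}\label{sec:steer}

Proposition \ref{prop:fluct} produces paths of small excess with a free endpoint. We now concatenate such paths, choosing their slopes so as to reach a prescribed point. Regularity bounds $H$ only from above, so the choice of slope has to adapt to the local form of $H$.

\begin{prop}\label{prop:steer}
In the setting of Theorem \ref{main:fluct}, $\cE_\lambda(0,q_n)\prec n^{1/3}$.
\end{prop}

Choose a closed ball $B$ centered at $0$ such that $\cK=\lambda+B$ lies in $\cU$ and
\[0\le Q(\delta):=H(\lambda+\delta)-H(\lambda)-\theta\cdot\delta\le C|\delta|^2\quad\text{on }B.\]
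For large $n$, Proposition \ref{prop:fluct} applies with $\eta=n^{-1/3}$ and $\kappa=C\eta^2$. Since that proposition is uniform over admissible triples, it gives
\begin{equation}\label{third}
|Y_n^\lambda|\prec n^{1/3}.
\end{equation}

Fix $\e\in(0,1/10)$. Put $\Delta=n^{1/3+\e}$ and $\rho=1/(16(d+1))$. For a point $p=(z,n-r)$, call $y=z-(n-r)\theta$ its \emph{offset}, and define
\[\Psi_p(\delta)=\delta\cdot y+rQ(\delta),\qquad\varphi(p)=-\min_B\Psi_p.\]
We think of $\varphi(p)$ as the deterministic cost of removing the offset in the remaining $r$ levels. It is nonnegative, and $\varphi(0)=0$. For $t$ at most the radius of $B$,
\begin{equation}\label{philow}
\varphi(p)\ge t|y|-Crt^2.
\end{equation}

\begin{lem}\label{lm:step}
W.o.p.\ the following holds. For every point $p$ at a level $n-r$ with $\Delta\le r\le n$ and $\varphi(p)\le\Delta\log^2n$, there is a point $p'$, lying $s=\lfloor\rho r\rfloor$ levels higher, such that
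\[\cE_\lambda(p,p')+\varphi(p')\le\varphi(p)+\Delta.\]
\end{lem}

\begin{proof}
By \eqref{philow} with $t=n^{-1/3}$, we have $n^{-1/3}|y|\le2\Delta\log^2n$. So there are only polynomially many such points $p$, and we may fix one. Write $\Psi=\Psi_p$ and $\varphi=\varphi(p)$. Let $\delta_*$ minimize $\Psi$ on $B$, and consider the compact convex set
\[S=\{\delta\in B:\Psi(\delta)+\varphi\le\Delta\}.\]

\emph{Step 1: slopes deep inside $S$ have small fluctuations.} On the ball $\{|\delta|\le n^{-1/3}\}$ we have $\Psi+\varphi\le4\Delta\log^2n$. Shrinking this ball toward $\delta_*$ and using convexity shows that $S$ contains a ball of radius $n^{-1/3}/(4\log^2n)$.

Let $\bar\delta$ be the centroid of $S$. By Minkowski's theorem on centroids (see \cite{Sch}), $\bar\delta-(\delta-\bar\delta)/d\in S$ for every $\delta\in S$. Convexity then gives $\bar\delta+(S-S)/(d+1)\subset S$. Put $G=(S-S)/(2(d+1))$. This symmetric convex body satisfies $\bar\delta+2G\subset S$. It contains the ball about $0$ of radius $\eta=n^{-1/3}/(4(d+1)\log^2n)$.

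On $S$, the function $Q$ is within $\Delta/r$ of an affine function. Hence $(\lambda+\delta,\eta,\Delta/r)$ is admissible for every $\delta\in\bar\delta+G$. For such $\delta$, Proposition \ref{prop:fluct} gives, w.o.p.,
\begin{equation}\label{small}
|Y_s^{\lambda+\delta}(p)|\le n^{\e/4}\bigl(\eta^{-1}+(\Delta/\eta)^{1/2}\bigr)\le\rho\Delta/2.
\end{equation}
Here we used $s\ge cn^{1/3}$, so that overwhelming probability in $s$ is also overwhelming in $n$.

\emph{Step 2: the choice of $p'$.} Let $p'$ be the endpoint of an optimal path for $h_s^{\lambda+\bar\delta}(p)$. Write its offset as $(1-s/r)y+w$. By \eqref{tilt} and the definition of $\Psi_{p'}$, for $\delta\in B$,
\begin{equation}\label{two}
\cE_{\lambda+\delta}(p,p')=\cE_\lambda(p,p')-\delta\cdot w+\tfrac sr\Psi(\delta),
\qquad
\Psi_{p'}(\delta)=\bigl(1-\tfrac sr\bigr)\Psi(\delta)+\delta\cdot w.
\end{equation}
W.o.p.\ $w$ takes one of polynomially many values. So \eqref{small} holds w.o.p.\ both at $\bar\delta$ and at a point $\delta$ that maximizes $\delta\cdot w$ over $\bar\delta+G$. For this $\delta$, the first identity in \eqref{two} gives
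\[(\delta-\bar\delta)\cdot w\le Y_s^{\lambda+\bar\delta}(p)-Y_s^{\lambda+\delta}(p)+\tfrac sr\bigl(\Psi(\delta)-\Psi(\bar\delta)\bigr)\le2\rho\Delta.\]
By the definitions of $G$ and $\rho$, it follows that
\begin{equation}\label{width}
|(\delta_1-\delta_2)\cdot w|\le\Delta/4\quad\text{for all }\delta_1,\delta_2\in S.
\end{equation}

\emph{Step 3: the change in $\varphi$.} Take any $\delta\in B$ and write $\Psi(\delta)+\varphi=L\Delta$, where $L\ge0$. By convexity, $\delta_*+(\delta-\delta_*)/\max(L,1)\in S$. Two applications of \eqref{width} give $(\bar\delta-\delta)\cdot w\le(L+2)\Delta/4$. By \eqref{two},
\begin{align*}
\cE_\lambda(p,p')-\Psi_{p'}(\delta)
&=Y_s^{\lambda+\bar\delta}(p)+(\bar\delta-\delta)\cdot w-\tfrac sr\Psi(\bar\delta)-\bigl(1-\tfrac sr\bigr)\Psi(\delta)\\
&\le\rho\Delta/2+(L+2)\Delta/4+\varphi-(1-\rho)L\Delta\\
&\le\varphi+\Delta.
\end{align*}
Maximizing over $\delta$ proves the lemma.
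\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:steer}]
Starting from $p_0=0$, apply Lemma \ref{lm:step} repeatedly to get points $p_j$ at levels $n-r_j$. Stop at the first $J$ with $r_J\le\Delta\log^2n$. Then $J\le C\log n$ and $r_J\ge\frac12\Delta\log^2n$.

We check that the lemma applies at each step. By subadditivity and induction,
\[\cE_\lambda(0,p_j)+\varphi(p_j)\le j\Delta.\]
By \eqref{third}, w.o.p.\ $\cE_\lambda(0,p_j)\ge-\Delta$ for all $j$. Hence $\varphi(p_j)\le(j+1)\Delta\le\Delta\log^2n$, as required.

At the end, $\cE_\lambda(0,p_J)\le J\Delta$ and $\varphi(p_J)=o(r_J)$. Since $t$ in \eqref{philow} can be taken arbitrarily small, the offset of $p_J$ is $o(r_J)$. So $p_J$ can be joined to $q_n$ by a path with $O(r_J)$ steps. In the CGM this uses $\theta\in(0,1)$. By Lemma \ref{lm:apriori}(a), that path has excess $\prec\Delta$. Thus $\cE_\lambda(0,q_n)\le n^{1/3+2\e}$ w.o.p.
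\end{proof}

\section{Proofs of the main theorems}

Theorem \ref{main:rough} was proved in Section \ref{sec:incr}.

\begin{proof}[Proof of Theorem \ref{main:fluct}]
Part (a) is \eqref{third}.

Part (b). Since $H(\lambda)=\lambda\cdot\theta-\mu(\theta,1)$, we have
\[\cE_\lambda(0,q_n)=T(0,q_n)-n\mu(\theta,1)+O(1).\]
The excess is bounded below by $Y_n^\lambda$ and above by Proposition \ref{prop:steer}.

Part (c). Both variables have polynomially bounded fourth moments. By the Cauchy-Schwarz inequality, the exceptional events in (a) and (b) contribute $o(1)$ to the second moments.

Part (d). By Lemma \ref{lm:apriori} and parts (a) and (b), all the paths in question have $\prec n$ steps and excess $\prec n^{1/3}$. By Proposition \ref{prop:fluct}, Lemma \ref{lm:local} holds with $\alpha=0$. Apply its part (b), with $\eta=n^{-1/3}$ and $\kappa=C\eta^2$, to the path that strays farthest from the line.
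\end{proof}

\begin{proof}[Proof of Corollary \ref{main:FPP}]
After a symmetry of the lattice, $\zeta=t(\theta,1)$ with $t>0$. Write the vector in \eqref{curv} as $\nu=(\lambda,\nu_{d+1})$.

By \eqref{curv}, $\mu^*(\nu)=1$ and $\mu^*$ is differentiable at $\nu$ with gradient $\zeta$. Hence $\mu(y)\ge\nu\cdot y$ for all $y$, with equality only on the ray through $\zeta$. This shows that $\lambda\in\cU$ and $H(\lambda)=-\nu_{d+1}$.

For $\delta\in\R^d$, put $\nu'=(\lambda+\delta,\,\nu_{d+1}-\theta\cdot\delta-C'|\delta|^2)$. Then $\nu'\cdot\zeta=1-tC'|\delta|^2$. If $C'$ is large and $\delta$ is small, \eqref{curv} gives $\mu^*(\nu')\le1$. Therefore $\mu(z,1)\ge\nu'\cdot(z,1)$ for all $z$, that is,
\[H(\lambda+\delta)\le H(\lambda)+\theta\cdot\delta+C'|\delta|^2.\]
So $\lambda$ is regular and $\nabla H(\lambda)=\theta$.

The point $\lfloor n\zeta\rfloor$ is within a bounded distance of $q_{\lfloor nt\rfloor}$, and $t\mu(\theta,1)=1$. The bound on the passage time now follows from Theorem \ref{main:fluct}(b). The other two claims follow as in the proofs of parts (c) and (d).
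\end{proof}

\appendix
\section{Proof of the auxiliary result}\label{app}

\begin{proof}[Proof of Lemma \ref{lm:runs}]
We first prove \eqref{base} for the CGM directly. Truncate the weights to $[-n^\e,n^\e]$, which w.o.p.\ does not change $h_n^\lambda(0)$. Resampling one level then changes $h_n^\lambda(0)$ by at most $2n^\e$. The bounded differences inequality and Lemma \ref{lm:center} give $|Y_n^\lambda|\prec n^{1/2}$, uniformly on compact sets of slopes.

Let $g(\lambda)=H(\lambda+1)-H(\lambda)$. This function is nondecreasing, and by \eqref{Martin} it takes values in $(0,1)$. Since $H(\lambda)\ge\lambda-\mu(1,1)$, it tends to $1$ as $\lambda\to\infty$.

Let $\gamma$ be optimal for $h_n^\lambda(0)$, and let $p=(z,s)$ be a point on it with $s\ge n^{2/3}$. With the convention $Y_0^\lambda=0$,
\[\cE_\lambda(0,p)=Y_n^\lambda-Y_{n-s}^\lambda(p)\prec n^{1/2},\]
where we use Lemma \ref{lm:apriori}(c) when $n-s$ is small. Also $\cE_{\lambda\pm1}(0,p)\ge Y_s^{\lambda\pm1}$. So \eqref{tilt} gives, w.o.p.,
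\begin{equation}\label{dir}
g(\lambda-1)-o(1)\le z/s\le g(\lambda)+o(1).
\end{equation}

Fix $J$ with $(2/3)^J<\e$, and let $\lambda_0=\lambda\in\cK$. Choose $\lambda_1,\dots,\lambda_J$ so that $g(\lambda_1-1)>\max_{\cK}g$ and $g(\lambda_{j+1}-1)>g(\lambda_j)$ for $1\le j<J$. Put $n_0=n$ and $n_{j+1}=\lceil n_j^{2/3}\rceil$. Let $\gamma^0=\gamma$. For $j\ge1$, let $\gamma^j$ be the rightmost geodesic from $0$ to an optimal endpoint for $h_{n_j}^{\lambda_j}(0)$.

By \eqref{dir}, w.o.p.\ $\gamma^j$ lies to the left of $\gamma^{j+1}$ at level $n_{j+1}$. Since $\gamma^{j+1}$ is a rightmost geodesic, the path-crossing argument shows that $\gamma^j$ lies weakly to its left at all lower levels too. Hence $\gamma$ lies weakly to the left of $\gamma^J$ up to level $n_J$. By \eqref{dir} again, $\gamma^J$ ends strictly to the left of $(n_J,n_J)$. So one of the first $n_J$ steps of $\gamma$ is $(0,1)$, and $n_J<\lfloor n^\e\rfloor$ for large $n$. By symmetry, one of them is also $(1,1)$.

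Finally, a run of $n^\e$ equal steps would start at a point $p$ with $n'\ge\lfloor n^\e\rfloor$ levels remaining. The rest of the path is optimal for $h_{n'}^\lambda(p)$. Apply the above with $n'$ in place of $n$, and take a union bound over $p$.
\end{proof}

\end{document}
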